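# The fluctuation exponent of directed polymers in dimension $d+1$ is $O(1/d)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Gaussian random walk in $\mathbb R^d$, reweighted by a Gaussian potential that is independent in time and has finite range in space. Its free energy is the height function of the KPZ equation with kick forcing. We prove that at every positive temperature, the free energy of a polymer of length $n$ is within $O(n^{A/d})$ of its linear approximation, with exponential tails, where $A$ is a universal constant. Consequently the wandering exponent is at most $\frac12+\frac A{2d}$. The order $1/d$ is the one predicted by Wolf and Kertész and by Kim and Kosterlitz.

## 1. Introduction

A directed polymer is a random walk that is attracted to the favorable parts of a random environment [17]. At low temperature, the free energy of a polymer of length $n$ is expected to fluctuate on a scale $n^{\chi}$, and its endpoint to wander a distance $n^{\zeta}$. These Kardar–Parisi–Zhang (KPZ) exponents should depend only on the spatial dimension $d$. Integrable models give $\chi=1/3$ and $\zeta=2/3$ when $d=1$. For $d\ge2$ there is no accepted prediction of their values, and their behavior for large $d$ has been debated since the 1980s.

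The dissertation of Bates [6] develops methods for localization and fluctuations that do not need integrability. It repeatedly compares high-dimensional polymers with polymers on trees, for which $\chi=0$. This paper makes that comparison quantitative. We show that $\chi\le A/d$, however low the temperature.

### 1.1. Model and assumptions

Let $\varphi:\mathbb R^d\to[0,\infty)$ be smooth and supported in $\{|x|\le\rho/2\}$. Let $\omega=(\omega_t)_{t\ge1}$ be independent white noises on $\mathbb R^d$, with law $\mathbb P$. Given an inverse temperature $\beta>0$, set
$$V_t=\beta\,\varphi*\omega_t,\qquad \varsigma^2=\operatorname{Var}V_t(x).$$
Let $P$ be the law of a random walk $\gamma$ started at $0$ with standard Gaussian steps. The *polymer measure* and *partition function* are
$$\mu_n(d\gamma)=\frac1{Z_n}e^{\sum_{t=1}^nV_t(\gamma_t)}P(d\gamma),\qquad Z_n=\int e^{\sum_{t=1}^nV_t(\gamma_t)}P(d\gamma).$$
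The limit $p=\lim n^{-1}\mathbb E\log Z_n$ exists by superadditivity. By the Feynman–Kac formula, $\log Z_n$ has the law of $h((n+1)^-,x)$, where
$$\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\textstyle\sum_{k\ge1}V_k(x)\,\delta(t-k),\qquad h(0,\cdot)=0 .$$
Models of this kind are studied in [4, 5].

### 1.2. An overview of known results

Wolf and Kertész [28] conjectured $\chi=1/(2d+1)$, and Kim and Kosterlitz [19] conjectured $\chi=1/(d+2)$. Neither formula fits modern simulations exactly, but the order $1/d$ is supported by renormalization calculations [10] and numerical fits [23]. It has also been argued that $\chi$ vanishes above a finite dimension [20], and that it decays more slowly than $1/d$ [2].

Rigorous bounds valid at all temperatures are much weaker. Gaussian concentration gives $\chi\le1/2$, which leads to $\zeta\le3/4$ [22, 4]. The method of Benjamini, Kalai and Schramm [9] improves the fluctuation scale to $\sqrt{n/\log n}$ for lattice polymers [1]; see [6, Chapter 5] for a survey. A power saving was obtained only recently, for rotationally invariant first-passage percolation. The planar variance bound is due to Basu, Sidoravicius and Sly [7], and the following result to Armstrong and Bou-Rabee.

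**Theorem A** ([3, Theorem 1.1]). *Consider first-passage percolation on $\mathbb R^d$, $d\ge2$, with density $\psi(k*\omega)$, where $\omega$ is a white noise, $k$ is smooth, radial and supported in the unit ball, and $\psi$ is continuous and bounded between two positive constants. For some $\varepsilon>0$, the passage time over distance $n$ deviates from its linear approximation with exponential tails on the scale $n^{(1-\varepsilon)/2}$.*

In a different direction, Ben Arous and Kivimae [8] compute wandering exponents in a mean-field limit, where the dimension is sent to infinity first. In this paper $d$ is fixed as $n\to\infty$.

### 1.3. Results

**Theorem 1.1.** *There is a universal constant $A$ such that for every $d$, $\varphi$ and $\beta$,*
$$\sup_{n\ge1}\ \mathbb E\exp\Big(\frac{|\log Z_n-np|}{n^{A/d}}\Big)<\infty .$$
*In particular, $\operatorname{Var}(\log Z_n)=O(n^{2A/d})$ and $\mathbb E\log Z_n=np+O(n^{A/d})$.*

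The constant $A$ is large, so the theorem says nothing new in low dimensions. We do not address lower bounds.

For $s\in[0,1]$, sample $\gamma$ in the environment $\omega$ and $\gamma'$ in the environment $s\omega+\sqrt{1-s^2}\,\omega'$, where $\omega'$ is an independent copy of $\omega$. Let $\mathcal R_n(s)$ be the expected *overlap* $n^{-1}\sum_{t\le n}\mathbb E\,R(\gamma_t-\gamma_t')$, where $R$ is the covariance function of $V_t$.

**Corollary 1.2.** *There is $C_*=C_*(d,\varphi,\beta)$ such that for all $n\ge 1$, $x\ge0$, unit vectors $e$, and $s\in[0,1)$,*
$$\mathbb E\,\mu_n\big(\gamma_n\cdot e\ge x\,n^{\frac12+\frac A{2d}}\big)\le C_*\exp(-x^2/4),\qquad \mathcal R_n(s)\le\frac{C_*\,n^{2A/d-1}}{1-s}.$$

Behind these results is an estimate on fractional moments. The exponent of $m$ below is predicted to be $1/\chi$, as in Kardar's cubic law for $d=1$ [18].

**Theorem 1.3.** *There is a universal $c>0$ such that for every $d,\varphi,\beta$ there is $C_*$ with*
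$$0\le\lim_{n\to\infty}\frac1n\log\mathbb EZ_n^m-mp\le C_*m^{cd}\qquad\text{for all }m\in[0,1].$$

### 1.4. Notation

The symbols $c,C$ denote positive universal constants, which in particular do not depend on $d$. The constants $C_*$ and $m_0>0$ may depend on $d,\varphi,\beta$. All of them may change from line to line. A *dyadic* number is one of $1,2,4,\dots$. We write $g_t$ for the centered Gaussian density on $\mathbb R^d$ with covariance $tI$. In the lemmas and propositions we assume $d\ge2$.

## 2. Proof sketch

Tilt the law of the environment by $Z^m$, for small $m$. Let $\lambda(m)$ be the quantity bounded in Theorem 1.3. We will show, in essence, that $\lambda(8m)\ge e^{cd}\lambda(m)$.

Sample two polymers $\gamma,\gamma'$ in the tilted environment, and let $\eta=\gamma'-\gamma$. Invariance of the noise under shears gives
$$m\,\mathbb E|\gamma_t-\gamma_0|^2+\tfrac{1-m}2\,\mathbb E|\eta_t-\eta_0|^2=dt .$$
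For $t$ of order $d/\lambda(8m)$, the first term is at most $dt/2$. So the second term is large. As in the droplet picture of Fisher and Huse [15], it comes from rare long excursions of $\gamma'$ away from $\gamma$. These must have total probability of order at least $m$.

The key estimate is that each dyadic excursion length contributes only $O(m/d)$. Hence the excursions are spread over at least $cd$ dyadic scales. Lengths above $d/\lambda(m)$ contribute little, and the desired inequality follows.

For the key estimate, log-concavity shows that the probability of a class of excursions is at most $4$ divided by its mean free energy cost. We must then show that this cost is at least of order $d/m$.

Splice consecutive excursions into one path. That path uses the environment near $\gamma$ only in short blocks of time. Keep those blocks, resample everything else, and move the blocks close to a straight line. This saves kinetic energy of order $d/m$ per excursion. If the new positions are slightly randomized, the move costs only a small multiple of $d$ in relative entropy per excursion. Unless the excursions were expensive, the new environment would violate the Gibbs variational principle.

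Section 3 contains preliminaries, and Section 4 states the excursion estimates. Section 5 deduces the main results. Section 6 proves the key estimate.

## 3. General preliminaries

### 3.1. Standard inequalities

We use the following facts, in which $\mathrm{KL}$ denotes relative entropy. Those stated for Gaussian vectors extend to our partition functions by Riemann sum approximation.

- **(I1)** [26] Integrating a log-concave function over some of its variables, against a log-concave measure, gives a log-concave function.
- **(I2)** [24] If the density of $\nu$ is $e^{-m|v|^2/2}$ times a log-concave function, then any $\nu'$ can be coupled to $\nu$ so that $\mathbb E|v-v'|^2\le\frac2m\mathrm{KL}(\nu'\,|\,\nu)$.
- **(I3)** [25] Increasing functions of a Gaussian vector with nonnegative covariances are nonnegatively correlated.
- **(I4)** [12, Theorem 1] If $F$ is a convex Lipschitz function of a Gaussian vector, then $m\mapsto m^{-1}\log\mathbb Ee^{mF}$ is convex on $\mathbb R$.
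- **(I5)** One has $\nu'(F)\le\log\nu(e^F)+\mathrm{KL}(\nu'\,|\,\nu)$. If $\nu$ is a product measure and each coordinate belongs to at most $k$ of the sets $S_i$, then the marginals satisfy $\sum_i\mathrm{KL}(\nu'_{S_i}|\,\nu_{S_i})\le k\,\mathrm{KL}(\nu'\,|\,\nu)$ [21].

### 3.2. The periodic model and its tilts

To have exact stationarity in time, we work with loops. Let $N\to\infty$ along the factorials, so that any fixed integer eventually divides $N$. The notation $o(1)$ refers to this limit. It is uniform when $m$ is bounded below and the time scales involved are bounded above.

Let $(\omega_t)_{t\in\mathbb Z/N\mathbb Z}$ be independent white noises on the torus $\mathbb T=\mathbb R^d/N\mathbb Z^d$, and define $V_t$ as before. Write $\|x\|$ for the distance from $x$ to $N\mathbb Z^d$. A *loop* is an element of the group $\mathcal L=(\mathbb R^d)^{\mathbb Z/N\mathbb Z}/N\mathbb Z^d$, and a *lift* is a representative of it. The increments $\nabla\gamma_t=\gamma_t-\gamma_{t-1}$ do not depend on the lift. For $\mathcal A\subset\mathcal L$, set
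$$\mathcal Z(\mathcal A;\omega)=\int_{\mathcal A}\prod_tg_1(\nabla\gamma_t)\,e^{V_t(\gamma_t)}\,d\gamma,\qquad\mathcal Z=\mathcal Z(\omega)=\mathcal Z(\mathcal L;\omega),\qquad\mu(\mathcal A)=\frac{\mathcal Z(\mathcal A;\omega)}{\mathcal Z}.$$
For a periodic sequence $a$ in $\mathbb R^d$, define the *sheared* noise $\omega^a_t=\omega_t(\cdot+a_t)$. It has law $\mathbb P$ when $a$ is deterministic, and a change of variables gives
$$\mathcal Z(\omega^a)=\mathcal Z(\omega)\,\mu\big(e^{\langle\nabla a,\nabla\gamma\rangle-|\nabla a|^2/2}\big).\tag{3.1}$$

Define
$$p_N=\tfrac1N\mathbb E\log\mathcal Z,\qquad\lambda(m)=\tfrac1N\log\mathbb E\mathcal Z^m-mp_N,\qquad H(m)=m\lambda'(m)-\lambda(m).$$
The function $\lambda$ is convex, and both $\lambda$ and $H$ are continuous and nondecreasing on $[0,\infty)$. Gaussian concentration, (I4), and convexity give
$$0\le\lambda(m)\le\varsigma^2m^2/2,\qquad\lambda(m)\le H(m)\le\lambda(2m).\tag{3.2}$$

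For $m\in(0,\frac12]$, let
$$\mathbb Q_m(d\omega,d\gamma,d\gamma')=\frac{\mathcal Z^m}{\mathbb E\mathcal Z^m}\,\mathbb P(d\omega)\,\mu(d\gamma)\,\mu(d\gamma').$$
We write $\mathbb E_m$ for the expectation, including any auxiliary randomness, and we put $\eta=\gamma'-\gamma$. This measure is stationary in time and symmetric in $\gamma,\gamma'$.

Let $\mathrm{KL}(\omega')$ denote the relative entropy of the law of a random environment $\omega'$ with respect to $\mathbb P$. Under $\mathbb Q_m$ we have $\mathrm{KL}(\omega)=NH(m)$. By (I5), every $\omega'$ satisfies
$$m\,\mathbb E\log\mathcal Z(\omega')\le m\,\mathbb E_m\log\mathcal Z-NH(m)+\mathrm{KL}(\omega').\tag{3.3}$$

### 3.3. The environment seen from the polymer

Let $v=\nabla\gamma$, which lies in $\mathcal V=\{v:\sum_tv_t=0\}$, and let $U_t=V_t(\gamma_t+\cdot)$. Put
$$\widehat Z_{\mathcal A}(v,U)=\int_{\mathcal A}\exp\Big(\sum_t\big(U_t(\eta_t)-U_t(0)\big)-\langle v,\nabla\eta\rangle-\tfrac12|\nabla\eta|^2\Big)d\eta,\qquad\widehat Z=\widehat Z_{\mathcal L}.$$
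These functions are log-convex in $(v,U)$. Moreover,
$$w(\mathcal A):=\mu(\gamma+\mathcal A)=\widehat Z_{\mathcal A}/\widehat Z$$
is the conditional probability of $\{\eta\in\mathcal A\}$ given $(\omega,\gamma)$.

For fixed $\gamma$, the fields $U$ and $V$ have the same law under $\mathbb P$. So under $\mathbb Q_m$ the pair $(v,U)$ has density proportional to
$$e^{-m|v|^2/2}\ e^{m\sum_tU_t(0)}\ \widehat Z(v,U)^{m-1}\tag{3.4}$$
with respect to Lebesgue measure on $\mathcal V$ times the Gaussian law of $V$. Since $m<1$, all three factors are log-concave.

**Lemma 3.1.** *For every measurable $\mathcal A\subset\mathcal L$,*
$$\mathbb Q_m(\eta\in\mathcal A)\le\frac4{\mathbb E_m[-\log w(\mathcal A)]}.$$

*Proof.* Write $w=w(\mathcal A)$ and $q=\mathbb E_mw$. The function $(\widehat Z_{\mathcal A^c}+e^x\widehat Z_{\mathcal A})^{m-1}$ is log-concave in $(x,v,U)$. By (3.4) and (I1),
$$f(x)=\log\mathbb E_m(1-w+e^xw)^{m-1}$$
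is concave. We have $f(0)=0$ and $f'(0)=-(1-m)q$, so $f(x)\le-qx/2$ for $x\ge0$. On the event $\{w\le e^{-x}\}$ the integrand is at least $1/2$. Hence $\mathbb Q_m(-\log w\ge x)\le2e^{-qx/2}$. Now integrate over $x$. ∎

**Lemma 3.2.** *Let $D=D(\gamma)$ be a space-time region. Let $\omega^*$ agree with $\omega$ on $D$ and be a fresh white noise elsewhere. Suppose that for each $t$, either $D$ contains $\{t\}\times\{x:\|x-\gamma_t\|\le\rho/2\}$, or $\|\eta_t\|>\rho$ for all $\eta\in\mathcal A$. Then*
$$\mathbb E_m\log\mathcal Z(\gamma+\mathcal A;\omega)\le\mathbb E_m\log\mathcal Z(\gamma+\mathcal A;\omega^*).$$

*Proof.* Given $\gamma$, the noise has density proportional to $e^{\sum_tV_t(\gamma_t)}\mathcal Z^{m-1}$. Condition also on $\omega|_D$. The noise off $D$ is then a white noise shifted by $\beta\varphi(\gamma_t-\cdot)$ and reweighted by a decreasing function. Because $\varphi\ge0$, (I3) shows that removing the reweighting increases the mean of the increasing function $\log\mathcal Z(\gamma+\mathcal A;\cdot)$. By hypothesis, the shift off $D$ does not affect this function. ∎

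### 3.4. Increments

For $1\le t\le N$, define
$$\kappa_m(t)=\frac m{dt}\,\mathbb E_m|\gamma_t-\gamma_0|^2 .$$

**Lemma 3.3.** *The following hold.*

*(a) $\mathbb E_me^{m|\gamma_t-\gamma_0|^2/4t}\le2^{d/2}$ and $\mathbb E_m\max_{s\le t}|\gamma_s-\gamma_0|^2\le Cdt/m$.*

*(b) $\kappa_m(t)+\frac{1-m}{2dt}\,\mathbb E_m|\eta_t-\eta_0|^2=1-t/N$.*

*(c) For $2\le k\le d$, we have $\mathbb E_m\max_{s\le t}|\eta_s-\eta_0|^{2k}\le m\,(Cdt/m)^k$.*

*(d) For $m\le m'\le\frac12$, we have $\big|\sqrt{(m'/m)\,\kappa_m(t)}-\sqrt{\kappa_{m'}(t)}\big|\le\sqrt{2t\lambda(m')/d}$.*

*Proof.* Write $X=\gamma_t-\gamma_0$ and $X'=\gamma'_t-\gamma'_0$.

(a) For $b\in\mathcal V$, Jensen's inequality and (3.1) give
$$\mathbb E_me^{m\langle b,v\rangle}\le\mathbb E_m\,\mu(e^{\langle b,v\rangle})^m=e^{m|b|^2/2}.$$
By projection onto $\mathcal V$, we get $\mathbb E_me^{y\cdot X}\le e^{t|y|^2/2m}$ for all $y\in\mathbb R^d$. Averaging over $y\sim N(0,\frac m{2t}I)$ proves the first claim. It implies $\mathbb E_m|X|^{2k}\le(Cdt/m)^k$ for $k\le d$.

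If a process has increments over time $s$ of $L^{2k}$ norm at most $B\sqrt s$, with $k\ge2$, then dyadic chaining bounds the $L^{2k}$ norm of its maximum up to time $t$ by $CB\sum_{i\ge0}2^{i/2k}\sqrt{t2^{-i}}\le CB\sqrt t$. This proves the second claim.

(b) Let $b^i$ be the projection of $e_i\mathbf 1_{(0,t]}$ onto $\mathcal V$. The derivative of the logarithm of (3.4) in the direction $b^i$ is
$$-mX_i+(1-m)\,\mathbb E_m[X_i'-X_i\mid\omega,\gamma].$$
Integrate by parts against a polynomial vector field $\Phi(X)$, and symmetrize in $X,X'$. This gives
$$m\,\mathbb E_m[X\cdot\Phi(X)]+\tfrac{1-m}2\,\mathbb E_m\big[(X'-X)\cdot(\Phi(X')-\Phi(X))\big]=t\big(1-\tfrac tN\big)\,\mathbb E_m\operatorname{div}\Phi(X).$$
Now take $\Phi(x)=x$.

(c) Take $\Phi(x)=|x|^{2k-2}x$ instead. It satisfies $(x'-x)\cdot(\Phi(x')-\Phi(x))\ge4^{1-k}|x'-x|^{2k}$ and $\operatorname{div}\Phi\le3d|x|^{2k-2}$. Therefore
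$$\mathbb E_m|\eta_t-\eta_0|^{2k}\le 3\cdot4^k\,dt\,(Cdt/m)^{k-1}\le m(Cdt/m)^k,$$
and chaining completes the proof.

(d) By (3.4) and (I1), fact (I2) applies to the law of $v$ under $\mathbb Q_{m'}$. Also
$$\mathrm{KL}(\mathbb Q_m\,|\,\mathbb Q_{m'})=N\big[\lambda(m')-\lambda(m)-(m'-m)\lambda'(m)\big]\le N\lambda(m').$$
So the two laws of $v$ can be coupled with $\mathbb E|v-v'|^2\le2N\lambda(m')/m'$. The map sending $v$ to its $N$ cyclic sums of $t$ consecutive terms has operator norm at most $t$. By stationarity, the $L^2$ norms of $X$ under $\mathbb Q_m$ and $\mathbb Q_{m'}$ differ by at most $t\sqrt{2\lambda(m')/m'}$. Multiply by $\sqrt{m'/dt}$. ∎

## 4. Excursions

Call $t$ a *contact time* if $\|\eta_t\|\le\rho$. Define

- $q_m(T)$, the $\mathbb Q_m$-probability that none of $0,\dots,T-1$ is a contact time;
- $b_m(T)$, the $\mathbb Q_m$-probability that there are consecutive contact times $s<0<s'$ with $T\le s'-s<2T$.

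For dyadic $T\le T_1$ with $T_1\ge2$, stationarity gives
$$q_m(T)\le\sum_{\substack{T\le T'<T_1\\T'\text{ dyadic}}}b_m(T')+2q_m(T_1/2).\tag{4.1}$$

**Lemma 4.1.** *For $T\le N$, we have $q_m(T)\le4m/(TH(m))$.*

*Proof.* Let $\mathcal A$ be the set of loops $\eta$ with no contact in $\{0,\dots,T-1\}$. Let $\omega^*$ be obtained by resampling these $T$ layers. Applying (I5) to the cyclic shifts of the remaining set of layers gives $\mathrm{KL}(\omega^*)\le(N-T)H(m)$. Lemma 3.2 and (3.3) then give $m\,\mathbb E_m\log w(\mathcal A)\le-TH(m)$. Apply Lemma 3.1. ∎

**Lemma 4.2.** *For $t\ge1$,*
$$1-\kappa_m(t)\le C\sum_{T\le t\text{ dyadic}}\frac Tt\sqrt{\frac{q_m(T)}m}+\frac{C\rho^2}t+o(1).$$

*Proof.* Put $Y=\eta_t-\eta_0$. Let $\tau$ and $\tau'$ be the waiting times until a contact, starting from times $0$ and $t$ respectively. If $|Y|<N/2$, then $|Y|\le\|\eta_0\|+\|\eta_t\|$. Since $\mathbb E_m|Y|^4$ is bounded in $N$,
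$$\mathbb E_m|Y|^2\le4\,\mathbb E_m\big[\|\eta_0\|^2;\tau<t\big]+\mathbb E_m\big[|Y|^2;\max(\tau,\tau')\ge t\big]+o(1).$$
We have $\|\eta_0\|\le\rho+|\eta_\tau-\eta_0|$. By Cauchy–Schwarz and Lemma 3.3(c) with $k=2$,
$$\mathbb E_m\big[|\eta_\tau-\eta_0|^2;T\le\tau<2T\big]\le CdT\sqrt{q_m(T)/m}.$$
In the same way, the second term is at most $Cdt\sqrt{q_m(t)/m}$. Sum over dyadic $T$ and use Lemma 3.3(b). ∎

The key estimate is the following. Its proof is postponed to Section 6.

**Proposition 4.3.** *Let $m\le m_0$ and $e^{-d}\le\varepsilon\le1$. Let $T\in[m^{-1},m^{-2d}]$ be dyadic, and let $N$ be large depending on $m$. If $\kappa_m(L)\ge\varepsilon$ for all $L\in[T,3T]$, then*
$$b_m(T)\le C\varepsilon^{-15}\,\frac md .$$

## 5. Proofs of main results

### 5.1. A recursion for fractional moments

**Proposition 5.1.** *There are universal constants $c_0\in(0,1)$ and $d_0$ with the following property. If $d\ge d_0$, $m\le m_0$, $N$ is large depending on $m$, and $\lambda(m)\ge m^d$, then $\lambda(8m)\ge e^{c_0d}\lambda(m)$.*

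*Proof.* All tilts below lie in $[m,8\sqrt m]$ and all times are at most $3m^{-2d}$, so the $o(1)$ terms are uniform. The constants $C$ do not depend on $c_0$.

**Step 1.** *A weaker recursion.* Lemmas 4.1 and 4.2 give a universal $C_0\ge1$ such that for $m'\in[m,\sqrt m]$,
$$TH(m')\ge C_0\quad\Longrightarrow\quad\kappa_{m'}(T)\ge\tfrac12.\tag{5.1}$$
The term $C\rho^2/T$ is negligible here, because $H(m')\le2\varsigma^2m$. Since $\kappa\le1$, Lemma 3.3(d) gives
$$\sqrt{8\kappa_{m'}(T)}\le1+\sqrt{2T\lambda(8m')/d}.\tag{5.2}$$
Take $T=\lceil C_0/H(m')\rceil$ in (5.1) and (5.2). For $d_0$ large, we obtain
$$\lambda(8m')\ge\frac d{4C_0}H(m')\ge8^{15}\lambda(m').\tag{5.3}$$

**Step 2.** *Choice of scales.* Suppose that $\lambda(8m)<e^{c_0d}\lambda(m)$. Choose dyadic $t,T_0,T_1$ with
$$\tfrac d4<t\lambda(8m)\le\tfrac d2,\qquad1\le e^{2c_0d}\,T_0/t<2,\qquad d\le T_1H(m)<2d.$$
By (5.2), $\kappa_m(t)\le1/2$. Our supposition gives $tH(m)\ge t\lambda(m)\ge e^{-c_0d}$. Together with (3.2) and (5.3), this shows that for $m_0$ small,
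$$m^{-1}\le T_0\le t\le T_1\le m^{-2d},\qquad T_1/t\le2de^{c_0d}.$$

We claim that
$$\kappa_m(T)\ge\varepsilon(T):=\tfrac1{320}\min(1,T/t)^{1/15}\qquad\text{for }T_0\le T\le3T_1.\tag{5.4}$$
If $TH(m)\ge C_0$, this follows from (5.1). Otherwise, let $k\ge1$ be minimal with $8^{15(k-1)}\ge t/T$. Then $8^k\le64\max(1,t/T)^{1/15}$, so $8^km\le\sqrt m$. By (5.3),
$$TH(8^km)\ge T\,8^{15(k-1)}\lambda(8m)\ge d/4\ge C_0 .$$
Hence $TH(m')=C_0$ for some $m'\in[m,8^km]$. For this $m'$ we have $\kappa_{m'}(T)\ge1/2$ and $T\lambda(m')\le C_0\le d/32$. Lemma 3.3(d) yields $\kappa_m(T)\ge m/(5m')$, which proves (5.4).

**Step 3.** *Summing over scales.* We have $\varepsilon(T_0)\ge e^{-d}$. So Proposition 4.3 gives $b_m(T)\le C(m/d)\max(1,t/T)$ for dyadic $T\in[T_0,T_1]$. By (4.1) and Lemma 4.1,
$$q_m(T)\le\frac{Cm}d\Big(\frac tT+c_0d+\log d\Big)\qquad\text{for dyadic }T\in[T_0,t].$$
For smaller $T$, Lemma 4.1 gives
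$$\sum_{T<T_0\text{ dyadic}}\frac Tt\sqrt{\frac{q_m(T)}m}\le C\sqrt{\frac{T_0/t}{tH(m)}}\le Ce^{-c_0d/2}.$$
Lemma 4.2 now shows that
$$\frac12\le1-\kappa_m(t)\le C\sqrt{c_0+\frac{\log d}d}+Ce^{-c_0d/2}+C\rho^2m+o(1).$$
This is false if we choose $c_0$ small, then $d_0$ large, then $m_0$ small, and then $N$ large. ∎

Set $\alpha=c_0d/\log8\le d$, and enlarge $d_0$ so that $\alpha\ge2$. For $d\ge d_0$ and $m\le m_0$, we claim that
$$\limsup_{N\to\infty}\lambda(m)\le Bm^\alpha,\qquad B=\max(1,\varsigma^2m_0^{-\alpha}).\tag{5.5}$$
Indeed, suppose $\lambda(m)\ge Bm^\alpha$ for a large $N$. Finitely many applications of Proposition 5.1 give the same inequality at some $m'\in(m_0,8m_0]$. Then $\lambda(m')>\varsigma^2$, contradicting (3.2).

### 5.2. Return to the original model

For $b\ge a+2$, define
$$Z_{a,b}(x,y)=\int\prod_{t=a+1}^bg_1(\nabla\gamma_t)\prod_{t=a+1}^{b-1}e^{V_t(\gamma_t)}\,d\gamma_t,\qquad\gamma_a=x,\quad\gamma_b=y .$$
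The endpoints appear only in the first and last Gaussian factors, so
$$(x,y)\mapsto\log Z_{a,b}(x,y)+\tfrac12|x|^2+\tfrac12|y|^2\quad\text{is convex.}\tag{5.6}$$
This remains true if the integral is restricted by any condition on $\gamma_{a+1},\dots,\gamma_{b-1}$.

The next lemma uses a coarse-graining similar to that of [13].

**Lemma 5.2.** *For fixed $n\ge2$ and $m\in(0,\frac12]$,*
$$\frac{\log\mathbb EZ_n^m}n-o(1)\le\frac{\log\mathbb E\mathcal Z^m}N\le\frac{\log\mathbb EZ_n^m+C_*\log(n/m)}n+o(1).$$

*Proof.* First read $Z_n$ as the partition function in the periodic environment. Let $K_n(x,y)=Z_{0,n}(x,y)e^{V_n(y)}$ and $W_n=K_n(0,0)/g_n(0)$. By shear invariance, $K_n(x,y)$ has the law of $g_n(y-x)W_n$.

Let $Q,Q'$ denote unit lattice cubes. By (5.6), the supremum of $Z_{0,n}$ over $Q\times Q'$ is at most $e^d$ times its maximum over the vertices. Since $V_n$ is independent of $Z_{0,n}$,
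$$\sum_{Q'}\mathbb E\sup_{Q\times Q'}K_n^m\le C_*\sum_{y\in\mathbb Z^d}g_n(y)^m\,\mathbb EW_n^m\le C_*(n/m)^{d/2}\,\mathbb EW_n^m.\tag{5.7}$$
Jensen's inequality and (5.7) give
$$\mathbb EW_n^m\le\mathbb EZ_n^m\le C_*(n/m)^{d/2}\,\mathbb EW_n^m .$$
Jensen's inequality also gives $\mathbb E\mathcal Z^m\ge(N^dg_N(0))^m\,\mathbb EW_N^m$ and $\mathbb EZ_N^m\ge(\mathbb EZ_n^m)^{N/n}$. These prove the first inequality.

For the second, decompose $\mathcal Z$ according to the cubes visited at multiples of $n$. Subadditivity of $x\mapsto x^m$, independence, and (5.7) give
$$\mathbb E\mathcal Z^m\le N^d\big(C_*(n/m)^{d/2}\,\mathbb EZ_n^m\big)^{N/n}.$$

Finally, couple the periodic and original noises so that they agree on $[-N/2,N/2)^d$. For fixed $n$, the periodic $Z_n$ then converges in $L^1$ to the original one. ∎

*Proof of Theorems 1.1 and 1.3.* Take $A=\max(d_0,2\log 8/c_0)$ and $c=\min(2/d_0,c_0/\log8)$. For $d<d_0$, both theorems follow from Gaussian concentration and $0\le\mathbb E\log Z_n\le n\varsigma^2/2$. So assume $d\ge d_0$.

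The sequence $p_N$ is bounded. Let $p^*$ be a subsequential limit. By (5.5) and Lemma 5.2, the function $\psi(m)=m^{-1}\log\mathbb EZ_n^m$ satisfies
$$-C_*\log(n/m)\le m\,\big(\psi(m)-np^*\big)\le Bnm^\alpha\qquad\text{for }m\le m_0.\tag{5.8}$$
For large $n$, take $m=n^{-1/\alpha}$. Then $\psi(m)$ and $\psi(2m)$ are within $C_*m^{-1}\log n$ of $np^*$. By (I4), $\psi(-m)\ge3\psi(m)-2\psi(2m)$. Therefore
$$\mathbb E\exp\big(n^{-1/\alpha}|\log Z_n-np^*|\big)\le n^{C_*}.$$
In particular $p^*=p$. Raising the integrand to the power $n^{-1/\alpha}$ and using Jensen's inequality proves Theorem 1.1, since $2/\alpha\le A/d$.

The limit in Theorem 1.3 exists by superadditivity, and the lower bound is Jensen's inequality. The upper bound follows from (5.8) for $m\le m_0$, and from Gaussian concentration for $m>m_0$. ∎

*Proof of Corollary 1.2.* Let $\sigma=n^{A/d}$. For $y\ge0$, Markov's inequality and a shear of slope $ye/n$ give
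$$\mu_n(\gamma_n\cdot e\ge y)\le \exp(-y^2/2n)\,Z_n'/Z_n,$$
where $Z_n'$ has the law of $Z_n$. The left side is at most $1$, so we may raise the right side to the power $1/(2\sigma)$. Cauchy–Schwarz and Theorem 1.1 give the first claim.

The Gaussian covariance formula [11] states that $\operatorname{Var}(\log Z_n)=n\int_0^1\mathcal R_n(s)\,ds$, with $\mathcal R_n$ nonnegative and nondecreasing. This gives the second claim. ∎

## 6. Proof of Proposition 4.3

### 6.1. Reduction to two lemmas

Let $\theta=c_1\varepsilon$, where $c_1$ is a small universal constant. Let $K$ be dyadic with $\theta^{-7}\le K<2\theta^{-7}$, and set
$$\ell=T/K,\qquad r=\theta^{-1}\sqrt{d\ell/m}.$$
For $m_0$ small, $\ell$ is a positive integer and $r\ge2\rho$. Fix a multiple $L\in[T,3T]$ of $\ell$, and let $J=N/L$.

Say that a lift of $\eta$ is *detached in period $j$* if there is no contact time in the interval $(jL+2\ell,(j+1)L-2\ell)$, and $|\eta_t|\le r$ at both endpoints of this interval. Define two classes of loops.

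- $\mathcal A_j$ consists of the loops having a lift that is detached in period $j$ and satisfies $|\eta_s|,|\eta_{s'}|\le\rho$ for some $s\in(jL,jL+\ell]$ and $s'\in[(j+1)L-\ell,(j+1)L)$.
- $\mathcal B$ consists of the loops having a lift that is detached in every period.

The first lemma says that excursions can be spliced together cheaply. The second says that the resulting loops are expensive.

**Lemma 6.1.** $\ \mathbb E_m\log w(\mathcal B)\ge J\,\mathbb E_m\log w(\mathcal A_0)-C_*Jm^{-1/2}\log(L/m)-d\log N.$

**Lemma 6.2.** $\ m\,\mathbb E_m\log w(\mathcal B)\le-J\varepsilon d/8+d\log N.$

*Proof of Proposition 4.3.* Since $L\le3m^{-2d}$ and $\varepsilon\ge e^{-d}$, the lemmas give $\mathbb E_m[-\log w(\mathcal A_0)]\ge\varepsilon d/(16m)$ for $m_0$ small and $N$ large. By Lemma 3.1,
$$\mathbb Q_m(\eta\in\mathcal A_0)\le64m/(\varepsilon d).$$

Suppose $s<0<s'$ are consecutive contact times with $T\le s'-s<2T$. There are multiples $u,L$ of $\ell$ such that $s\in(u,u+\ell]$ and $s'\in[u+L-\ell,u+L)$. Here $L\in[T,3T]$, and there are at most $CK^2$ possible pairs $(u,L)$.

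Shift time so that $u=0$. If $\eta\notin\mathcal A_0$, then $\eta$ oscillates by more than $r/2$ on $[0,2\ell]$ or on $[L-2\ell,L]$, or by more than $N/2$ on $[0,L]$. By Lemma 3.3(c) with $k=d$, these events have total probability at most $2m(C\theta^2)^d+o(1)$, which is at most $m/d$. Hence
$$b_m(T)\le\frac{CK^2m}{\varepsilon d}\le C\varepsilon^{-15}\frac md .\qquad∎$$

### 6.2. Proof of Lemma 6.1

Fix a lift of $\gamma$. For $s,s'$ as in the definition of $\mathcal A_j$, let $\widetilde Z_{s,s'}$ be the restriction of $Z_{s,s'}$ to paths whose difference from $\gamma$ is detached in period $j$. By the Markov property of $\mu$,
$$w(\mathcal A_j)\le\sum_{s,s'}\ \max_{|x-\gamma_s|,\,|y-\gamma_{s'}|\le\rho}\frac{\widetilde Z_{s,s'}(x,y)}{Z_{s,s'}(x,y)}.$$
In each period, choose $s,s',x,y$ maximizing this ratio. This produces random times $t_1<\dots<t_{2J}$ and points $\mathbf x=(x_i)$ with $|x_i-\gamma_{t_i}|\le\rho$.

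Let $G(\mathbf y)=\prod_iZ_{t_i,t_{i+1}}(y_i,y_{i+1})$, with indices read cyclically. Let $\widetilde G$ be the same product with $\widetilde Z$ in the factors of odd index. Then
$$\log\widetilde G(\mathbf x)\ge\log G(\mathbf x)+\sum_j\log w(\mathcal A_j)-2J\log\ell .$$

By (5.6), both $\log G(\mathbf y)+|\mathbf y|^2$ and $\log\widetilde G(\mathbf y)+|\mathbf y|^2$ are convex. Put $\bar V_t=\sup_{|y|\le\rho+1}|V_t(\gamma_t+y)|$. Restrict to loops that are within distance $1$ of $x_i$ at each time $t_i$. Jensen's inequality then gives
$$\log\mathcal Z(\gamma+\mathcal B;\omega)\ge\log\widetilde G(\mathbf x)-\sum_i\bar V_{t_i}-C_*J .$$
With $\boldsymbol\gamma=(\gamma_{t_i})$, convexity also gives
$$\log G(\mathbf x)\ge\log G(\boldsymbol\gamma)-\rho\sum_i|\partial_{y_i}\log G(\boldsymbol\gamma)|-C_*J .$$
The function $f(\mathbf y)=G(\mathbf y)e^{\sum_iV_{t_i}(y_i)}/\mathcal Z$ is the density under $\mu$ of the positions at the times $t_i$. Combining the last three displays,
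$$\log w(\mathcal B)\ge\sum_j\log w(\mathcal A_j)+\log f(\boldsymbol\gamma)-2\sum_i\bar V_{t_i}-\rho\sum_i|\partial_{y_i}\log G(\boldsymbol\gamma)|-C_*J\log L.\tag{6.1}$$
It remains to bound the three random error terms. Each $t_i$ takes at most $\ell$ values.

*The potentials.* Given $\gamma$ and the other layers, $V_t$ has density proportional to $e^{V_t(\gamma_t)}\nu(e^{V_t})^{m-1}$ with respect to its original law, for some probability measure $\nu$ on $\mathbb T$. By Jensen's inequality, this function has mean at least $e^{-\varsigma^2/2}$ and is bounded by $e^{V_t(\gamma_t)}\nu(e^{-(1-m)V_t})$. So the density has $L^2$ norm at most $C_*$. It follows that $\mathbb E_me^{\bar V_t}\le C_*$, and hence $\mathbb E_m\bar V_{t_i}\le C_*\log L$.

*The gradients.* For fixed $a,b$, the vector $\partial_x\log Z_{a,b}(\gamma_a,\gamma_b)$ is a conditional expectation of $\gamma_{a+1}-\gamma_a$. Likewise $\partial_y\log Z_{a,b}(\gamma_a,\gamma_b)$ is a conditional expectation of $\gamma_{b-1}-\gamma_b$. Both therefore obey the exponential bound of Lemma 3.3(a) with $t=1$. Taking a maximum over $\ell^2$ pairs $(a,b)$ gives
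$$\mathbb E_m|\partial_{y_i}\log G(\boldsymbol\gamma)|\le C_*m^{-1/2}\log L .$$

*The density.* Let $h$ be the density under which $y_1$ is uniform on $\mathbb T$ and the next $2J-1$ increments are independent $N(0,(L/m)I)$ vectors. For each deterministic choice of the times, $\mathbb E_m[h(\boldsymbol\gamma)/f(\boldsymbol\gamma)]\le1$. Summing over the $\ell^{2J}$ choices and using Jensen's inequality,
$$\mathbb E_m\log f(\boldsymbol\gamma)\ge\mathbb E_m\log h(\boldsymbol\gamma)-2J\log\ell\ge-d\log N-C_*J\log(L/m).$$
The last step uses the maximal bound in Lemma 3.3(a).

Take expectations in (6.1) and use stationarity. ∎

### 6.3. Proof of Lemma 6.2

**Step 1.** *Moving the blocks.* Let $\delta=\lceil\sqrt{\ell/m}\,\rceil$, which divides $N$. Fix a lift of $\gamma$, and let $z_u$ be the point of $\delta\mathbb Z^d$ nearest to $\gamma_u$. Then $|z_u-\gamma_u|\le\delta\sqrt d/2\le r$.

Call a time $u$ *good* if $|\gamma_{u+t}-\gamma_u|\le r$ for all $|t|\le2\ell$, and *bad* otherwise. By Lemma 3.3(a),
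$$\mathbb Q_m(u\text{ is bad})\le C\theta^2.\tag{6.2}$$
The *block* $\hat\omega_u$ is the noise $(\omega_{u+t}(z_u+\cdot))_{|t|\le2\ell}$. It is restricted to the ball $\{\|x\|\le3r\}$ if $u$ is good, and unrestricted if $u$ is bad.

Let $\mathcal C_0=\{jL:0\le j<J\}$. Form $\omega^*$ by keeping the blocks at the times in $\mathcal C_0$ and resampling all other noise. Lemma 3.2 applies to $\mathcal B$ and gives
$$\mathbb E_m\log\mathcal Z+\mathbb E_m\log w(\mathcal B)\le\mathbb E_m\log\mathcal Z(\gamma+\mathcal B;\omega^*).\tag{6.3}$$

Let $M=\lceil3\theta^{-2}\rceil^d$. By a volume comparison, there is a set $\mathcal Y$ of $M$ points in $\{|x|\le Cr\theta^{-2}\}$ at mutual distances at least $7r$. For good $u\in\mathcal C_0$, choose $y_u\in\mathcal Y$ uniformly and independently. For bad $u$, put $y_u=0$.

Let $a$ be the periodic sequence that equals $z_u-y_u$ on $[u-2\ell,u+2\ell]$ for each $u\in\mathcal C_0$, and is affine in between. Define $\omega^\sharp=(\omega^*)^a$. Thus $\omega^\sharp$ consists of the blocks $\hat\omega_u$, now centered at the points $y_u$, and fresh noise elsewhere.

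**Step 2.** *The gain in free energy.* Let $X_j=\gamma_{(j+1)L}-\gamma_{jL}$ and $A_j=a_{(j+1)L}-a_{jL}$. Then $|X_j-A_j|\le Cr\theta^{-2}$. For $\gamma'\in\gamma+\mathcal B$, let $\Delta_j=\gamma'_{(j+1)L-2\ell}-\gamma'_{jL+2\ell}$. By the definition of $\mathcal B$,
$$|\Delta_j-X_j|\le R_j:=2r+|\gamma_{jL+2\ell}-\gamma_{jL}|+|\gamma_{(j+1)L}-\gamma_{(j+1)L-2\ell}|.$$
Lemma 3.3(a) gives $\mathbb E_mR_j^2\le Cr^2$. For every such $\gamma'$, the exponent in (3.1) satisfies
$$\langle\nabla a,\nabla\gamma'\rangle-\tfrac12|\nabla a|^2=\sum_j\frac{|\Delta_j|^2-|\Delta_j-A_j|^2}{2(L-4\ell)}\ge\sum_j\Big(\frac{|X_j|^2}{4L}-\frac{C(R_j^2+r^2\theta^{-4})}L\Big).$$
By hypothesis, $\mathbb E_m|X_j|^2\ge\varepsilon dL/m$. By the choice of $K$, we have $r^2\theta^{-4}/L\le\theta d/m$. So (3.1), applied to $\omega^*$, and (6.3) give
$$m\,\mathbb E_m\log\mathcal Z(\omega^\sharp)\ge m\,\mathbb E_m\log\mathcal Z+m\,\mathbb E_m\log w(\mathcal B)+Jd\,(\varepsilon/4-C\theta).\tag{6.4}$$

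**Step 3.** *The cost in entropy.* This step is a soft covering argument, in the spirit of [27, 16]. Let $E_0$ be the set of bad times in $\mathcal C_0$, and condition on it. For $S\subset\mathcal C_0$, let $f_S$ be the conditional density of $(\hat\omega_u)_{u\in S}$ with respect to white noise, with $f_\varnothing=1$. It exists because the $z_u$ take finitely many values in $\mathbb T$.

The conditional density of $\omega^\sharp$ with respect to $\mathbb P$ is an average over the $M^{J-|E_0|}$ possible placements $\mathbf y'$. The term for $\mathbf y'$ is $f_{\mathcal C_0}$, evaluated on the noise that $\omega^\sharp$ shows at the positions $\mathbf y'$.

Suppose $\mathbf y'$ agrees with the true placement $\mathbf y$ exactly on $S\supset E_0$. At the other positions the noise is fresh, because the balls of radius $3r$ around the points of $\mathcal Y$ are disjoint. So given $\mathbf y$ and the blocks, this term has mean $f_S((\hat\omega_u)_{u\in S})$. There are at most $M^{J-|S|}$ such placements. By Jensen's inequality and (6.2),
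$$\mathbb E_m\mathrm{KL}(\omega^\sharp\mid E_0)\le\mathbb E_m|E_0|\log M+\mathbb E_m\log\Xi_0\le CJ\theta d+\mathbb E_m\log\Xi_0,\tag{6.5}$$
where $\mathrm{KL}(\omega^\sharp\mid E_0)$ refers to the conditional law, and
$$\Xi_0=\sum_{S\subset\mathcal C_0}M^{-|S|}f_S\big((\hat\omega_u)_{u\in S}\big).$$

**Step 4.** *Bounding $\Xi_0$.* The positions $z_u$, $u\in\mathcal C_0$, are far apart and hence costly to specify. We therefore treat many time shifts of $\mathcal C_0$ at once. The counting resembles that for greedy lattice animals [14].

Let $F=\lfloor L/5\ell\rfloor$ and $\mathcal C_i=\mathcal C_0+5\ell i$ for $0\le i<F$. Define $f^i_S$ and $\Xi_i$ as above, conditioning on the set of bad times in $\mathcal C_i$. By stationarity, all the $\Xi_i$ have the same law.

Let $\mathcal C=\bigcup_i\mathcal C_i\subset[0,N)$, and let $E$ be the set of bad times in $\mathcal C$. Then $|\mathcal C|=FJ$. Cyclically consecutive elements of $\mathcal C$ are between $5\ell$ and $10\ell$ apart, so their blocks use disjoint layers of noise. For $S\subset\mathcal C$, put
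$$I_S(z)=\sum_{u<u'\text{ consecutive in }S}\frac{|z_{u'}-z_u|^2}{\delta^2\,|\mathcal C\cap(u,u']|}.$$
By Cauchy–Schwarz, $I_S(z)\le I_{\mathcal C}(z)$. By Lemma 3.3(a), $\mathbb E_mI_{\mathcal C}(z)\le Cd|\mathcal C|$.

Define a function of the environment alone by
$$\Theta(\omega)=\sum_{E'\subset\mathcal C}\ \sum_{S\subset\mathcal C}\ \sum_{z'}\theta^{|E'|}M^{-|S|}e^{-\theta I_S(z')}\prod_{i<F}f^i_{S\cap\mathcal C_i}.$$
Here $z'$ ranges over $(\delta\mathbb Z^d)^S/N\mathbb Z^d$. The densities are those corresponding to the bad set $E'$, and they are evaluated on the noise around the positions $z'$. (A density conditioned on a null event is taken to be $1$.) Keeping only the terms with the true $E$ and $z$ gives
$$\prod_i\Xi_i\le\theta^{-|E|}e^{\theta I_{\mathcal C}(z)}\,\Theta.\tag{6.6}$$

Under $\mathbb P$, each product of densities in $\Theta$ has mean $1$. For $k\ge1$,
$$\sum_{x\in\mathbb Z^d}e^{-\theta|x|^2/k}\le\big(1+\sqrt{\pi k/\theta}\big)^d\le(3/\theta)^de^{\theta dk}.$$
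Since $M^{-1}(3/\theta)^d\le\theta$, summing over $z'$, $S$ and $E'$ yields
$$\mathbb E\Theta\le N^d(1+\theta)^{2|\mathcal C|}e^{\theta d|\mathcal C|}.$$
By (I5), $\mathbb E_m\log\Theta\le NH(m)+\log\mathbb E\Theta$. Take logarithms and expectations in (6.6), use (6.2), and divide by $F$. We obtain
$$\mathbb E_m\log\Xi_0\le NH(m)+CJ\theta d+d\log N.\tag{6.7}$$

**Step 5.** *Conclusion.* Apply (3.3) to the conditional law of $\omega^\sharp$ given $E_0$, and average. By (6.5) and (6.7),
$$m\,\mathbb E_m\log\mathcal Z(\omega^\sharp)\le m\,\mathbb E_m\log\mathcal Z+CJ\theta d+d\log N .$$
Comparing with (6.4) gives
$$m\,\mathbb E_m\log w(\mathcal B)\le-Jd\,(\varepsilon/4-C\theta)+d\log N .$$
Since $\theta=c_1\varepsilon$, the lemma follows once $c_1$ is small enough. ∎

## 7. Open problems

1. Does $d\,\chi(d)$ converge at low temperature? Is the Kim–Kosterlitz value $1/(d+2)$ an upper bound in every dimension?
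2. Prove Theorem 1.1 for the lattice polymers of [6], or for first-passage percolation. Our argument relies on continuous shears and on the log-concavity of (3.4).
3. Extend the theorem to zero temperature and to noise that is white in time. Our constants $C_*$ depend on $\beta$, and (5.6) uses discrete time.
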